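\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\lt}{\underline{\tau}}
\newcommand{\ut}{\overline{\tau}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\swapnumbers \numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[The rank-one theorem along vector fields]{The rank-one theorem for maps of bounded variation along general vector fields}
\author{Claude}
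\date{Autonomous unpublished manuscript}

\begin{abstract}
Alberti's theorem states that the singular part of the derivative of a BV map has rank one. Don, Massaccesi and Vittone extended it to a special class of Carnot groups, leaving open even the first Heisenberg group. We prove the theorem for every family of smooth vector fields satisfying H\"ormander's condition, with no restriction on the step or on singular points, and for every family of real-analytic vector fields. It holds for derivatives of any order, and the singular part is a symmetric tensor although the fields do not commute. The proof reads off the singular mass of a measure from the tail of a maximal function, and transports this tail by Hyt\"onen's asymptotic form of Marcinkiewicz interpolation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The derivative of a map $u\colon\Omega\to\R^m$ of bounded variation on an open set $\Omega\subseteq\R^n$ is a matrix of measures, which may have a singular part with respect to Lebesgue measure. Confirming a conjecture of Ambrosio and De Giorgi, Alberti \cite{Al} proved that the density of this part with respect to its total variation has rank one. Thus, on the singular set, all components of $u$ vary in one and the same direction. This is a basic tool for variational problems with linear growth (see \cite{AFP}). Shorter proofs were later found by De Philippis and Rindler \cite{DPR} and by Massaccesi and Vittone \cite{MV}.

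In sub-Riemannian geometry, partial derivatives are replaced by smooth real vector fields $X_1,\dots,X_r$ on $\Omega$, and bounded variation means that each $X_iu$ is a measure \cite{FSS,GN}. More generally, for a word $\alpha=(i_1,\dots,i_k)$ of length $|\alpha|=k$ and for $\nu\in\R^r$, put
\[
  X^\alpha:=X_{i_1}\cdots X_{i_k},\qquad \nu^\alpha:=\nu_{i_1}\cdots\nu_{i_k}.
\]
We write $u\in BV^k_X(\Omega;\R^m)$ if $X^\alpha u\in L^1_\loc$ for $0\le|\alpha|<k$ and $X^\alpha u$ is a Radon measure for $|\alpha|=k$. These measures have a polar decomposition
\begin{equation}\label{eq:polar}
  D^k_Xu:=(X^\alpha u)_{|\alpha|=k}=P\,|D^k_Xu|,\qquad P=(P_\alpha)_{|\alpha|=k},\quad |P|=1.
\end{equation}
The rank-one problem asks whether, for $k=1$, the matrix $P$ has rank one almost everywhere with respect to the singular part $|D_X^1u|^s$.

Don, Massaccesi and Vittone \cite{DMV} answered this positively for a class of Carnot groups containing the Heisenberg groups $\mathbb H^n$ with $n\ge2$. Their proof follows \cite{MV}. It needs the rectifiability of boundaries of sets of finite perimeter, as well as an algebraic condition that fails in $\mathbb H^1$, and they left $\mathbb H^1$ and general Carnot groups open. A version for RCD spaces is due to Antonelli, Brena and Pasqualetto \cite{ABP}, but this class does not contain non-abelian Carnot groups. We solve the problem in the following form, where $\operatorname{Lie}(x)\subseteq\R^n$ is the span at $x$ of the $X_i$ and their iterated brackets.

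\begin{theorem}\label{thm:main}
Let $X_1,\dots,X_r$ be smooth real vector fields on an open set $\Omega\subseteq\R^n$. Assume one of the following:
\begin{enumerate}[\rm(1)]
\item\label{it:H} H\"ormander's condition holds, that is, $\operatorname{Lie}(x)=\R^n$ for all $x\in\Omega$;
\item\label{it:const} more generally, $\dim\operatorname{Lie}(x)$ is locally constant;
\item\label{it:an} the fields are real-analytic.
\end{enumerate}
Let $k\ge1$ and $u\in BV_X^k(\Omega;\R^m)$. Then for $|D_X^ku|^s$-almost every $x$ there are unit vectors $\nu(x)\in\R^r$ and $a(x)\in\R^m$ such that
\begin{equation}\label{eq:main}
  P_\alpha(x)=\nu(x)^\alpha\,a(x)\qquad\text{for all }|\alpha|=k.
\end{equation}
\end{theorem}

We add a few remarks on the scope of the theorem.
\begin{enumerate}[\rm(a)]
\item Case \eqref{it:H} with $k=1$ is the rank-one theorem in all Carnot groups, and also in structures that are not equiregular, such as those of Grushin and Martinet. The statement is local, so it applies to every sub-Riemannian manifold with a smooth volume. We know of no earlier proof in these settings beyond \cite{DMV}, although our knowledge of the most recent preprints may be incomplete.
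\item For coordinate fields, the case $k\ge2$ is known \cite{Al,DPR}. There the tensor $P$ is symmetric from the start. In our setting it is not, and its symmetry on the singular set is part of the conclusion.
\item No further restriction on $P$ holds in general. In a Carnot group, every tensor \eqref{eq:main} is realised by a map that depends on a single coordinate of the first layer.
\item We do not know whether the theorem holds for arbitrary smooth fields.
\end{enumerate}

The analytic core is a criterion in which each equation controls only one pure power of one field.

\begin{theorem}\label{thm:crit}
Let $X_1,\dots,X_r$ satisfy H\"ormander's condition, and let $N\ge1$ and $x_0\in\Omega$. There are a neighbourhood $U$ of $x_0$ and a constant $C$ with the following property. If real Radon measures $\mu$ and $\sigma_{i\beta}$ on $\Omega$ satisfy
\begin{equation}\label{eq:system}
  X_i^N\mu=\sum_{|\beta|\le N}X^\beta\sigma_{i\beta},\qquad i=1,\dots,r,
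\end{equation}
then their singular parts satisfy
\begin{equation}\label{eq:crit}
  |\mu^s|\le C\sum_{i=1}^r\sum_{|\beta|=N}|\sigma_{i\beta}^s|\qquad\text{as measures on }U.
\end{equation}
\end{theorem}

The closest earlier work is the structure theorem of De Philippis and Rindler \cite{DPR} and its adaptation to Carnot groups by De Philippis, Marchese, Merlo, Pinamonti and Rindler \cite{DMMPR}, who used hypoelliptic estimates to prove the converse of Pansu's theorem. From \cite{DPR} we take the strategy of freezing the polar and playing a weak-type $(1,1)$ estimate against positivity. On a group, a qualitative form of Theorem \ref{thm:crit} is within reach of the method of \cite{DMMPR}. The new points here are the criterion for general fields and the reduction of Theorem \ref{thm:main} to it.

Here are three consequences.

\begin{corollary}\label{cor:bracket}
In the setting of Theorem \ref{thm:main}, let $k\ge2$ and $u\in BV^k_X$. Then $Bu\in L^1_\loc$ for every bracket $B$ of length $k$ of the fields $X_i$. In particular, $[X_i,X_j]u$ has no singular part when $u\in BV_X^2$.
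\end{corollary}

\begin{corollary}\label{cor:normal}
In the setting of Theorem \ref{thm:main}, let $f,g\in BV^1_X(\Omega;\R)$ have polars $\nu_f$ and $\nu_g$. Then $\nu_f=\pm\nu_g$ almost everywhere with respect to $|D^1_Xf|^s\wedge|D^1_Xg|^s$.
\end{corollary}

For indicator functions in Carnot groups, Corollary \ref{cor:normal} is the locality of the horizontal normal, proved by Ambrosio and Scienza \cite{AS}.

\begin{corollary}\label{cor:div}
Assume H\"ormander's condition. Let $T=(T_{ij})$ be an $r\times r$ matrix of real Radon measures such that $\sum_jX_jT_{ij}$ is a Radon measure for each $i$. Then $\det(\mathrm dT/\mathrm d|T|)=0$ at $|T|^s$-almost every point.
\end{corollary}

This extends to all H\"ormander systems the fact behind the converse Rademacher and Pansu theorems of \cite{DPR,DMMPR}.

\subsection{Main tool: tails of maximal functions}

The reduction to Theorem \ref{thm:crit} is easiest to see in $\mathbb H^1$. Suppose that the derivative of $u=(u^1,u^2)$ is exactly the identity matrix times a positive measure $\mu$:
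\[
  X_1u^1=X_2u^2=\mu,\qquad X_2u^1=X_1u^2=0.
\]
For commuting fields we would get $X_1\mu=X_2\mu=0$, which need not hold here. However, $[X_1,X_2]$ is central, so
\[
  X_2^2X_1=(X_2X_1-[X_1,X_2])X_2.
\]
Hence $X_2^2\mu=0$, and likewise $X_1^2\mu=0$. For general fields, a high enough power has the same effect up to terms of lower order. This leads to \eqref{eq:system}.

To prove Theorem \ref{thm:crit}, we use an idea that Hyt\"onen \cite{Hy} introduced for the singular values of commutators. He showed that the lower limit of $\lambda|\{|F|>\lambda\}|^{1/p}$ can be passed through the operators of the Marcinkiewicz theorem, at the price of an exponent $\theta<1$. He then removed this exponent by means of a matching bound for the weak norm. We run this scheme with $p=1$ and $\lambda\to\infty$, for the quantities
\begin{equation}\label{eq:tails}
  \lt(F):=\liminf_{\lambda\to\infty}\lambda|\{|F|>\lambda\}|,\qquad
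  \ut(F):=\limsup_{\lambda\to\infty}\lambda|\{|F|>\lambda\}|.
\end{equation}
They vanish on integrable functions, and therefore ignore all error terms of lower order. That such tails detect singular measures is classical in Euclidean space; see for instance \cite{Va}.

The system \eqref{eq:system} does not directly control the Hardy--Littlewood maximal function $M\mu$. It controls a maximal function $M_\phi\mu$ built from a kernel $\phi$ with many vanishing moments, which therefore changes sign. Asymptotic interpolation closes the gap. For a positive singular measure $\mu$, it gives
\begin{equation}\label{eq:scheme}
  \|\mu\|\lesssim\lt(M\mu)\lesssim\lt(M_\phi\mu)^{1/2}\|M_\phi\mu\|_{L^{1,\infty}}^{1/2}
  \lesssim\lt(M_\phi\mu)^{1/2}\|\mu\|^{1/2},
\end{equation}
so that $\|\mu\|\lesssim\lt(M_\phi\mu)$. On the other side, \eqref{eq:system} bounds $M_\phi\mu$ by maximal singular integrals of the $\sigma_{i\beta}$ plus an integrable function.

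Section \ref{sec:prelim} fixes the notation, derives the corollaries and recalls the Rothschild--Stein coordinates. Section \ref{sec:tails} justifies \eqref{eq:scheme}. In Section \ref{sec:sio} we construct $\phi$ and prove Theorem \ref{thm:crit}. Case \eqref{it:H} of Theorem \ref{thm:main} is proved in Section \ref{sec:rank}, and the other two cases in Section \ref{sec:leaves}.

\section{Definitions and preliminaries}\label{sec:prelim}

\subsection{Measures and operators}

Measures are regarded as distributions, so that $\pair{X_i\sigma}{\varphi}=\pair{\sigma}{X_i^*\varphi}$ with $X_i^*=-X_i-\operatorname{div}X_i$. We write $\sigma^s$ for the singular part of $\sigma$, $\|\sigma\|$ for its total mass, and $|E|$ for the Lebesgue measure of a set $E$.

Let $\D_k$ be the space of operators $\sum_{|\alpha|\le k}c_\alpha X^\alpha$ with smooth coefficients. Then $\D_j\D_k\subseteq\D_{j+k}$, and $[A,c]\in\D_{k-1}$ for $A\in\D_k$ and smooth $c$. Hence the coefficients may equally well be written to the right of the $X^\alpha$. If $\bar\alpha$ is the reversed word, then
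\begin{equation}\label{eq:adjoint}
  (X^\alpha)^*-(-1)^{|\alpha|}X^{\bar\alpha}\in\D_{|\alpha|-1}.
\end{equation}

Let $\mu$ be a positive Radon measure and $P$ a Borel map into a finite-dimensional space. We call a pair $(x_0,P^0)$ \emph{typical} if it lies in the support of the image of $\mu$ under $x\mapsto(x,P(x))$. Thus $(x,P(x))$ is typical for $\mu$-almost every $x$. For a typical pair, the inequality
\begin{equation}\label{eq:impossible}
  \mu\le C|P-P^0|\,\mu\quad\text{on a neighbourhood of }x_0
\end{equation}
is impossible, because $\{|P-P^0|<1/C\}$ has positive measure in each such neighbourhood.

\begin{proof}[Proof of Corollaries \ref{cor:bracket} and \ref{cor:normal}, assuming Theorem \ref{thm:main}]
A bracket of length $k\ge2$ has the form $B=\sum_{|\alpha|=k}c_\alpha X^\alpha$, with constants satisfying $\sum c_\alpha\nu^\alpha=0$ for all $\nu$. So \eqref{eq:main} gives $(Bu)^s=0$.

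For the second corollary, take $u=(f,g)$ and $\mu=|D^1_Xu|^s$. Then $(D^1_Xf)^s=a_1\nu\mu$ and $(D_X^1g)^s=a_2\nu\mu$. Both polars equal $\pm\nu$ almost everywhere with respect to $\min(|a_1|,|a_2|)\mu$, which is the measure in question.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:div}, assuming Theorem \ref{thm:crit}]
Let $\mu=|T|^s$ and $P=\mathrm dT/\mathrm d|T|$. Suppose that $(x_0,P^0)$ is typical and $P^0$ is invertible. The fields $W_i=\sum_jP^0_{ij}X_j$ satisfy H\"ormander's condition, and
\[
  W_i\mu=\sum_jX_j(P^0_{ij}\mu-T_{ij})+\text{a measure}.
\]
Each $X_j$ is a constant combination of the $W_i$. Theorem \ref{thm:crit} with $N=1$ therefore yields \eqref{eq:impossible}, a contradiction.
\end{proof}

\subsection{Free vector fields}

Let $G$ be the free nilpotent group of step $\kappa$ with $r$ generators, and let $Y_1,\dots,Y_r$ be the corresponding left-invariant fields. We use exponential coordinates $z=(z_j)$ for a homogeneous basis of its Lie algebra. The dilations are $\delta_tz=(t^{w_j}z_j)$ with integers $w_j\ge1$. Put $Q=\sum w_j$ and $\|z\|=\sum|z_j|^{1/w_j}$. Lebesgue measure is a Haar measure, and $Y_i^*=-Y_i$. For a function $h$ on $G$, let $h_t=t^{-Q}h\circ\delta_{1/t}$.

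We need the lifting and approximation theorems of Rothschild and Stein \cite[Theorems 4 and 5]{RS}, and the comparison of distances of Nagel, Stein and Wainger \cite{NSW}. A detailed account is in \cite[Chapter 10]{BB}.

\begin{theorem}[\cite{RS,NSW}]\label{thm:RS}
Suppose that the brackets of length at most $\kappa$ of the $X_i$ span $\R^n$ at $x_0$. One can add variables $x'$ and find smooth fields
\[
  \widetilde X_i=X_i+\sum_lb_{il}(x,x')\partial_{x'_l}
\]
on a neighbourhood $V$ of $(x_0,0)$ in $\R^{\dim G}$, which satisfy H\"ormander's condition, and a smooth map $\Theta\colon V\times V\to G$, such that for $\xi,\eta\in V$:
\begin{enumerate}[\rm(i)]
\item $\Theta(\eta,\xi)=-\Theta(\xi,\eta)$, and $\Theta(\xi,\cdot)$ is a diffeomorphism onto a neighbourhood of $0$;
\item in the coordinates $z=\Theta(\xi,\cdot)$ we have $\widetilde X_i=Y_i+\sum_jc_{ij}(\xi,z)\partial_{z_j}$, where $c_{ij}$ is smooth and the Taylor series of $c_{ij}(\xi,\cdot)$ at $0$ contains only monomials of weighted degree at least $w_j$;
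\item the Carnot--Carath\'eodory distance $d$ of the $\widetilde X_i$ satisfies $d(\xi,\eta)\sim\|\Theta(\xi,\eta)\|$ near $(x_0,0)$.
\end{enumerate}
\end{theorem}

For a measure $\sigma$ we have $\widetilde X^\alpha(\sigma\otimes\mathrm dx')=(X^\alpha\sigma)\otimes\mathrm dx'$ and $(\sigma\otimes\mathrm dx')^s=\sigma^s\otimes\mathrm dx'$. So Theorem \ref{thm:crit} for the $\widetilde X_i$ implies it for the $X_i$. \emph{From here to the end of Section \ref{sec:sio}, we drop the tildes and assume that the $X_i$ themselves satisfy} (i)--(iii) \emph{near $x_0$.}

\subsection{Kernels}

Balls are taken with respect to $d$. Choose $R$ so small that $B(x_0,10R)$ is relatively compact in the region where (i)--(iii) hold. Put
\[
  U=B(x_0,R),\qquad Z=B(x_0,3R).
\]
By (i) and (iii), small balls have measure $|B(x,t)|\sim t^Q$. Also $|B(x,t)\cap Z|\sim t^Q$ for $x\in Z$ and $t\le6R$: moving from $x$ towards $x_0$ along an almost shortest path, one finds a ball of radius comparable to $t$ inside $B(x,t)\cap Z$. Thus $Z$ is a space of homogeneous type. All function norms, and the tails \eqref{eq:tails}, are taken on $Z$.

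For $h\in C_c^\infty(G)$ we write
\[
  h_t(x,y):=h_t(\Theta(x,y)),\qquad h_t\sigma(x):=\int h_t(x,y)\ud\sigma(y).
\]
Only finitely many functions $h$ will occur, and they depend only on $G$ and $N$. We fix $c\ge1$ and a small $t_0=2^{-j_0}\le\min(1,R/c)$ such that, for all of them and all $t\le t_0$, the kernel $h_t(x,y)$ is supported in $\{d(x,y)<ct\}$. Implicit constants may depend on these choices, but never on the measures.

\begin{lemma}\label{lem:kernel}
Let $0<t\le t_0$ and $x\in Z$.
\begin{enumerate}[\rm(1)]
\item On $Z\times Z$, the kernel $h_t$ is $O(t^{-Q})$, and it is $d$-Lipschitz in each variable with constant $O(t^{-Q-1})$.
\item There is a function $J\sim1$ such that both $\int h_t(x,y)\ud y$ and $\int h_t(y,x)\ud y$ equal $J(x)\int_Gh+O(t)$.
\item If $\sigma$ has compact support in $U$ and $|\alpha|=N$, then
\begin{equation}\label{eq:parts}
  t^N\pair{X^\alpha\sigma}{h_t(x,\cdot)}=(-1)^N(Y^{\bar\alpha}h)_t\sigma(x)+O\big(t^{1-Q}|\sigma|(B(x,ct))\big).
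\end{equation}
If $|\alpha|<N$, the same holds without the first term on the right.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinates $z=\delta_{1/t}\Theta(x,\cdot)$, the field $tX_i$ becomes
\[
  Y_i+t\sum_jt^{-w_j}c_{ij}(x,\delta_tz)\partial_{z_j}.
\]
By (ii) and Taylor's formula, the functions $t^{-w_j}c_{ij}(x,\delta_tz)$ and all their $z$-derivatives are bounded on compact sets, uniformly in $x$ and $t$. Therefore
\begin{equation}\label{eq:deriv}
  t^{|\alpha|}X^\alpha_yh_t(x,y)=(Y^\alpha h)_t(x,y)+O(t^{1-Q})1_{\{d(x,y)<ct\}}.
\end{equation}
Together with \eqref{eq:adjoint}, this gives (3). Integrating \eqref{eq:deriv} with $|\alpha|=1$ along horizontal paths gives (1) in the variable $y$. The substitution $z=\Theta(x,y)$ has a smooth non-vanishing Jacobian, and $|z|=O(t)$ on the support of $h_t$; this gives (2) for the first integral. The remaining assertions follow from $\Theta(y,x)=-\Theta(x,y)$, on replacing $h(z)$ by $h(-z)$.
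\end{proof}

\section{Asymptotic interpolation and singular mass}\label{sec:tails}

This section shows that a maximal function detects the singular mass of a positive measure even if its kernel changes sign. For a measure $\sigma$ and a function $F$ on $Z$, let
\[
  M\sigma(x):=\sup_{t>0}t^{-Q}|\sigma|(B(x,t)\cap Z),\qquad M_{1/2}F:=\big(M(|F|^{1/2})\big)^2.
\]
The operator $M$ maps finite measures to $L^{1,\infty}$, and it is bounded on $L^2$ and $L^\infty$. Given $\phi\in C_c^\infty(G)$ with $\int\phi=1$, put
\[
  M_\phi\sigma:=\sup_{j\ge j_0}|\phi_{2^{-j}}\sigma|\lesssim M\sigma.
\]

\begin{proposition}\label{prop:tail}
If $\mu\ge0$ has compact support in $U$, then
\[
  \lt(M_\phi\mu)\sim\ut(M_\phi\mu)\sim\|\mu^s\|.
\]
\end{proposition}

The tails are positively homogeneous, vanish on $L^1$, and satisfy
\begin{equation}\label{eq:sum}
  \lt(F_1+F_2)\le2\lt(F_1)+2\ut(F_2),\qquad \ut(F_1+F_2)\le2\ut(F_1)+2\ut(F_2).
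\end{equation}
We begin with the upper bound.

\begin{lemma}\label{lem:upper}
Let $S$ be a sublinear operator on measures with compact support in $U$. Assume that $\|S\sigma\|_{L^{1,\infty}}\lesssim\|\sigma\|$, and that $Sg\in L^2$ for bounded functions $g$. Then $\ut(S\sigma)\lesssim\|\sigma^s\|$.
\end{lemma}

\begin{proof}
Given $\eps>0$, write $\sigma=g+\sigma'$ with $g$ bounded and $\|\sigma'\|\le\|\sigma^s\|+\eps$. Since $\ut(Sg)=0$, \eqref{eq:sum} gives $\ut(S\sigma)\lesssim\|\sigma^s\|+\eps$.
\end{proof}

The next lemma is the case of \cite[Theorem 3.1]{Hy} with exponents $\frac12<1<\infty$ and $\lambda\to\infty$, applied to $M_{1/2}$. We reproduce Hyt\"onen's argument in this case.

\begin{lemma}[\cite{Hy}]\label{lem:Hy}
For $F\in L^{1,\infty}$, we have $\lt(M_{1/2}F)\lesssim\lt(F)^{1/2}\|F\|_{L^{1,\infty}}^{1/2}$.
\end{lemma}

\begin{proof}
We may assume $F\ge0$. Split $F$ at height $\lambda$, and use the $L^\infty$ bound of $M$ on the lower part and the weak-type bound on the upper part. For a suitable constant $C$ and every $b>0$,
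\begin{align*}
  \lambda|\{M_{1/2}F>C\lambda\}|
  &\lesssim\lambda^{1/2}\int_{\{F>\lambda\}}F^{1/2}
  =\lambda^{1/2}\int_0^\infty|\{F>\max(t,\lambda)\}|\frac{\mathrm dt}{2\sqrt t}\\
  &\le b^{1/2}\lambda|\{F>\lambda\}|+b^{-1/2}\|F\|_{L^{1,\infty}},
\end{align*}
where the last integral was split at $t=b\lambda$. Take the lower limit in $\lambda$, and then the infimum over $b$.
\end{proof}

\begin{lemma}\label{lem:HL}
If $\mu\ge0$ is singular and has compact support in $U$, then $\|\mu\|\lesssim\lt(M\mu)$.
\end{lemma}

\begin{proof}
A covering argument shows that $\mu$ is absolutely continuous on each set $\{M\mu\le L\}$. Hence $E=\{x\in U:M\mu(x)=\infty\}$ carries $\mu$. For large $\lambda$ and $x\in E$, let
\[
  t_x:=\sup\{t>0:\mu(B(x,t))>\lambda t^Q\},\qquad 0<t_x\le(\|\mu\|/\lambda)^{1/Q}\le R.
\]
Then $\mu(B(x,t_x))\ge\lambda t_x^Q$, so $M\mu\ge2^{-Q}\lambda$ on $B(x,t_x)$. Also $\mu(B(x,5t_x))\le\lambda(5t_x)^Q$. Choose disjoint balls $B(x,t_x)$ whose fivefold dilates cover $E$. Summing over them, we get
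\[
  \|\mu\|\lesssim\lambda\sum t_x^Q\lesssim\lambda|\{M\mu\ge2^{-Q}\lambda\}|.\qedhere
\]
\end{proof}

The link between $M$ and $M_\phi$ is an absorption argument of the kind used by Fefferman and Stein \cite{FS}.

\begin{lemma}\label{lem:FS}
If $\mu\ge0$ has compact support in $U$, then
\[
  M\mu\lesssim M_{1/2}(M_\phi\mu)+\|\mu\|\qquad\text{almost everywhere in }Z.
\]
\end{lemma}

\begin{proof}
Fix $x\in Z$ with $M\mu(x)<\infty$. Radii $t>t_0$ contribute $O(\|\mu\|)$ to $M\mu(x)$, so let $t\le t_0$. Take a $t^{-1}$-Lipschitz function $\zeta$ with $1_{B(x,t)}\le\zeta\le1_{B(x,2t)}$. For $0<\eps\le1/c$, choose a power of two $\rho\in(\eps t/2,\eps t]$. By Lemma \ref{lem:kernel}(1) and (2),
\[
  \int_Z\zeta(v)\phi_\rho(v,y)\ud v=J(y)\zeta(y)+O(\eps)1_{B(x,3t)}(y),\qquad y\in U.
\]
Integrating against $\mu\ge0$, we obtain
\[
  \mu(B(x,t))\lesssim\int_{B(x,2t)\cap Z}|\phi_\rho\mu|+\eps\mu(B(x,3t)).
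\]
On $B(x,2t)\cap Z$ we have the two bounds
\[
  |\phi_\rho\mu|\le M_\phi\mu,\qquad
  |\phi_\rho\mu|\lesssim\rho^{-Q}\mu(B(x,3t))\lesssim\eps^{-Q}M\mu(x).
\]
Use their geometric mean, divide by $t^Q$ and take the supremum over $t$. At the point $x$, this gives
\[
  M\mu\lesssim\eps^{-Q/2}(M\mu)^{1/2}\big(M_{1/2}(M_\phi\mu)\big)^{1/2}+\eps M\mu+\|\mu\|,
\]
with a constant independent of $\eps$. Fix $\eps$ small and absorb $M\mu$ on the left.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
Lemma \ref{lem:upper} gives $\ut(M_\phi\mu)\lesssim\ut(M\mu)\lesssim\|\mu^s\|$. If $\mu$ is singular, the first step of \eqref{eq:scheme} is Lemma \ref{lem:HL}, and the second follows from Lemmas \ref{lem:FS} and \ref{lem:Hy}. The third is the weak-type bound for $M$. As $\|\mu\|<\infty$, we conclude that $\|\mu\|\lesssim\lt(M_\phi\mu)$.

For general $\mu$, we have $M_\phi\mu^s\le M_\phi\mu+CM(\mu-\mu^s)$. The last term has zero tail by Lemma \ref{lem:upper}. So \eqref{eq:sum} gives $\|\mu^s\|\lesssim\lt(M_\phi\mu^s)\lesssim\lt(M_\phi\mu)$.
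\end{proof}

\section{The singular integrals behind the system}\label{sec:sio}

We now choose $\phi$ so that the difference of two consecutive dilates can be tested against \eqref{eq:system}. The construction is a group analogue of the representation formulas of Smith \cite{Sm}. It starts from a special case of a theorem of Antonelli and Le Donne \cite{AL}, for which we give a direct proof. Both here and in Section \ref{sec:rank}, we use the identity
\begin{equation}\label{eq:binom}
  W^LA=\sum_{j=0}^L\binom Lj\,\big((\ad W)^jA\big)\,W^{L-j},\qquad(\ad W)A:=WA-AW,
\end{equation}
which holds in every associative algebra.

\begin{lemma}\label{lem:finite}
For each $K\ge1$, the space $\mathcal P_K$ of polynomials $p$ on $G$ with $Y_i^Kp=0$ for $i=1,\dots,r$ has finite dimension.
\end{lemma}

\begin{proof}
Since $(\ad Y_i)^\kappa Y_j=0$, identity \eqref{eq:binom} shows that $Y_j\mathcal P_K\subseteq\mathcal P_{K+\kappa}$. Consider the maps
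\[
  F(t_1,\dots,t_L)=\exp(t_1Y_{i_1})\cdots\exp(t_LY_{i_L}).
\]
For $p\in\mathcal P_K$ and $g\in G$, we have
\[
  p(g\exp(tY_j))=\sum_{l<K}\frac{t^l}{l!}(Y_j^lp)(g),\qquad Y_j^lp\in\mathcal P_{K+K\kappa}.
\]
By induction on $L$, the degree of $p\circ F$ is bounded in terms of $K$, $L$ and $\kappa$ only.

The one-parameter groups $\exp(tY_i)$ generate $G$, so the images of the countably many maps $F$ cover $G$. By Baire's theorem, one of these images has an interior point. For this $F$, the linear map $p\mapsto p\circ F$ is injective.
\end{proof}

\begin{lemma}\label{lem:phi}
There are $\phi,\psi_1,\dots,\psi_r\in C_c^\infty(G)$ such that $\int\phi=1$ and
\begin{equation}\label{eq:phi}
  \phi_{1/2}-\phi=\sum_{i=1}^rY_i^N\psi_i.
\end{equation}
\end{lemma}

\begin{proof}
Let $\U_e$ be the span of the operators $Y^\alpha$ with $|\alpha|=e$, and let $\mathcal H_e$ be the space of polynomials that are homogeneous of weighted degree $e$. The pairing $(A,p)\mapsto Ap(0)$ vanishes on $\U_e\times\mathcal H_{e'}$ for $e\ne e'$. A left-invariant operator is determined by its action on polynomials at $0$, and a polynomial is determined by its derivatives at $0$. Hence the pairing is non-degenerate on $\U_e\times\mathcal H_e$.

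Let $e\ge N$. If $p\in\mathcal H_e$ annihilates $\sum_i\U_{e-N}Y_i^N$, then each $Y_i^Np\in\mathcal H_{e-N}$ annihilates $\U_{e-N}$, so $p\in\mathcal P_N$. By Lemma \ref{lem:finite}, there is $D\ge N$ such that this forces $p=0$ for all $e\ge D$. Thus $\U_e=\sum_i\U_{e-N}Y_i^N$ for these $e$, and taking adjoints gives
\begin{equation}\label{eq:ideal}
  \U_e=\sum_{i=1}^rY_i^N\U_{e-N},\qquad e\ge D.
\end{equation}

Take $\varphi\in C_c^\infty(\R)$ with integral one and vanishing moments of orders $1,\dots,D-1$. Put $\phi(z)=\prod_j\varphi(z_j)$. The function $2^{w_j}\varphi(2^{w_j}\cdot)-\varphi$ has vanishing moments of orders $0,\dots,D-1$, so it is the $D$th derivative of a test function. Changing one factor at a time, we find
\[
  \phi_{1/2}-\phi=\sum_j\partial_{z_j}^Dh_j,\qquad h_j\in C_c^\infty(G).
\]

Each $\partial_{z_j}$ is a combination of left-invariant fields with polynomial coefficients \cite[Chapter 1]{FoS}. So $\partial_{z_j}^D$ is a finite sum of terms $qA$ with $q\in\mathcal H_{e'}$ and $A\in\U_e$. By homogeneity we need only keep the terms with $e-e'=Dw_j$, and for these $e\ge D$. Taking adjoints, we see that $\partial_{z_j}^Dh_j$ is a sum of terms $A^*(qh_j)$ with $A^*\in\U_e$ and $e\ge D$. Now apply \eqref{eq:ideal}.
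\end{proof}

\begin{remark}
For $N\ge3$, every $\phi$ as in Lemma \ref{lem:phi} must change sign. Indeed, if $z_1$ has weight one, then $Y_i^Nz_1^2=0$, and \eqref{eq:phi} forces $\int z_1^2\phi=0$. This is the reason for Proposition \ref{prop:tail}.
\end{remark}

\begin{lemma}\label{lem:CZ}
Let $h\in C_c^\infty(G)$ and $\int h=0$. For $\sigma$ with compact support in $U$, the function
\[
  T_h\sigma:=\sup_{L\ge j_0}\Big|\sum_{j=j_0}^Lh_{2^{-j}}\sigma\Big|
\]
satisfies $\ut(T_h\sigma)\lesssim\|\sigma^s\|$.
\end{lemma}

\begin{proof}
Take a Lipschitz function $\vartheta$ that equals one on $U$ and is supported in $B(x_0,2R)$. Put $K_j(x,y)=h_{2^{-j}}(x,y)\vartheta(y)$. These kernels are supported in $Z\times Z$ and obey the size and Lipschitz bounds of Lemma \ref{lem:kernel}(1). By Lemma \ref{lem:kernel}(2), their integrals in either variable are $O(2^{-j})$. For $i\le j$, write
\begin{align*}
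  \int K_i(x,v)K_j(y,v)\ud v
  &=\int\big(K_i(x,v)-K_i(x,y)\big)K_j(y,v)\ud v\\
  &\qquad+K_i(x,y)\int K_j(y,v)\ud v.
\end{align*}
This is $O(2^{i-j}2^{iQ})$, and it vanishes unless $d(x,y)\le2c2^{-i}$. The same holds for the transposed kernels. By Schur's test, $\|K_iK_j^*\|+\|K_i^*K_j\|\lesssim2^{-|i-j|}$ on $L^2(Z)$. By the Cotlar--Stein lemma, the sums $S_L=\sum_{j=j_0}^LK_j$ are bounded on $L^2(Z)$, uniformly in $L$.

The kernels of the $S_L$ are $O(d(x,y)^{-Q})$. In either variable, their increments over a distance $\ell\le d(x,y)/2$ are $O(\ell\,d(x,y)^{-Q-1})$. So the $S_L$ are Calder\'on--Zygmund operators on $Z$ with uniform constants. Their maximal truncations are therefore bounded on $L^2$ and of weak type $(1,1)$, uniformly in $L$ \cite[Chapter I, \S7]{St}.

For $L'\le L$, the function $S_{L'}f$ differs by $O(Mf)$ from the truncation of $S_Lf$ at radius $c2^{-L'}$. Hence $\max_{L'\le L}|S_{L'}f|$ satisfies the same two bounds. The weak-type bound extends to measures by weak approximation, because it involves finitely many continuous kernels. Let $L\to\infty$ and apply Lemma \ref{lem:upper}.
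\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Suppose first that $\mu\ge0$ and that all measures have compact support in $U$. Take $\phi$ and $\psi_i$ from Lemma \ref{lem:phi}. Put $h^{i\beta}=Y^{\bar\beta}\psi_i$ for $|\beta|=N$. These functions have integral zero, since $N\ge1$.

Test the $i$th equation in \eqref{eq:system} against $t^N(\psi_i)_t(x,\cdot)$, apply Lemma \ref{lem:kernel}(3) to both sides, and sum over $i$. By \eqref{eq:phi}, the result is
\begin{equation}\label{eq:increment}
  \phi_{t/2}\mu(x)-\phi_t\mu(x)=\sum_i\sum_{|\beta|=N}h^{i\beta}_t\sigma_{i\beta}(x)+O\big(t^{1-Q}\omega(B(x,ct))\big),
\end{equation}
where $\omega=\mu+\sum_i\sum_{|\beta|\le N}|\sigma_{i\beta}|$. The error term has $L^1$ norm $O(t\|\omega\|)$, and $\phi_{t_0}\mu$ is bounded. Summing \eqref{eq:increment} over $t=2^{-j}$ gives
\[
  M_\phi\mu\le\sum_i\sum_{|\beta|=N}T_{h^{i\beta}}\sigma_{i\beta}+F,\qquad F\in L^1(Z).
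\]
Since $\ut(F)=0$, Proposition \ref{prop:tail}, \eqref{eq:sum} and Lemma \ref{lem:CZ} yield
\begin{equation}\label{eq:mass}
  \|\mu^s\|\lesssim\lt(M_\phi\mu)\lesssim\sum_i\sum_{|\beta|=N}\|\sigma_{i\beta}^s\|.
\end{equation}

Next let $\mu\ge0$, with no assumption on the supports, and let $0\le\chi\in C_c^\infty(U)$. Commutators of $\chi$ with operators in $\D_N$ belong to $\D_{N-1}$ and have coefficients supported in $\operatorname{supp}\chi$. So $\chi\mu$ solves a system \eqref{eq:system} with compactly supported data, in which the measures of top order are $\chi\sigma_{i\beta}$. Applying \eqref{eq:mass} for all such $\chi$ proves \eqref{eq:crit}.

Finally, let $\mu=\mu_+-\mu_-$ be signed, and let $\Sigma$ denote the double sum in \eqref{eq:crit}. Moving $X_i^N\mu_-$ to the right side of \eqref{eq:system} gives $\mu_+^s\lesssim\mu_-^s+\Sigma$ on $U$. Restrict this to a Borel set that carries $\mu_+$ and is null for $\mu_-$, to get $\mu_+^s\lesssim\Sigma$. The same argument applies to $\mu_-$.
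\end{proof}

\section{From the criterion to rank one}\label{sec:rank}

We return to the original fields and assume H\"ormander's condition. Fix $x_0\in\Omega$. For some $\kappa$, the brackets of length at most $\kappa$ contain a frame on a neighbourhood $V$ of $x_0$. On $V$, every smooth vector field therefore belongs to $\D_\kappa$. This is the substitute for nilpotency.

\begin{lemma}\label{lem:ore}
Let $W=\sum_iw_iX_i$ with $w\in\R^r$. If $|\alpha|=l+1$ and $N\ge(l+1)\kappa$, then on $V$,
\[
  W^NX^\alpha\in\D_{N+l}\,W+\D_{N+l}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:binom} with $L=N$ and $A=X^\alpha$. The terms with $j<N$ lie in $\D_{N+l}W$. By the Leibniz rule, the last term $(\ad W)^NX^\alpha$ is a linear combination of products
\[
  \big((\ad W)^{j_0}X_{i_0}\big)\cdots\big((\ad W)^{j_l}X_{i_l}\big),\qquad j_0+\dots+j_l=N.
\]
A factor with exponent $j$ lies in $\D_{j+1}$. At least one exponent satisfies $j\ge\kappa$. The corresponding factor is a vector field, so it lies in $\D_\kappa\subseteq\D_j$. Hence the product lies in $\D_{N+l}$.
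\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in case \eqref{it:H}]
Let $\mu=|D^k_Xu|^s$, and let $P$ be as in \eqref{eq:polar}. It suffices to show that $P^0$ has the form \eqref{eq:main} whenever $(x_0,P^0)$ is typical. Note that $|P^0|=1$. We work on $V$ and put $N=k\kappa$.

Let $\mathcal M$ be the space of real Radon measures $\sigma$ such that $|\sigma^s|\le g|P-P^0|\mu$ for some locally bounded function $g$. It contains $L^1_\loc$ and is stable under multiplication by smooth functions. For each component $u^j$ of $u$,
\begin{equation}\label{eq:frozen}
  X^\alpha u^j-P^{0,j}_\alpha\mu\in\mathcal M\quad\text{if }|\alpha|=k,\qquad
  X^\alpha u^j\in\mathcal M\quad\text{if }|\alpha|<k.
\end{equation}
Write $\D_N\mathcal M$ for the finite sums of distributions $A\sigma$ with $A\in\D_N$ and $\sigma\in\mathcal M$. Call $w\in\R^r$ \emph{good} if $W=\sum w_iX_i$ satisfies $W^N\mu\in\D_N\mathcal M$.

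\subsubsection*{Step 1: The good vectors do not span $\R^r$}
Otherwise they contain a basis. The corresponding fields $W_1,\dots,W_r$ satisfy H\"ormander's condition and define the same spaces $\D_N$. Writing coefficients on the right, we get
\[
  W_i^N\mu=\sum_{|\beta|\le N}W^\beta\sigma_{i\beta},\qquad\sigma_{i\beta}\in\mathcal M.
\]
Since $\mu$ is singular, Theorem \ref{thm:crit} gives \eqref{eq:impossible}, a contradiction. So we can fix a unit vector $\nu$ that is orthogonal to all good vectors.

\subsubsection*{Step 2: Each slot of $P^0$ is parallel to $\nu$}
We prove by induction on $l=0,\dots,k$ that there are numbers $c^j_\gamma$ with
\begin{equation}\label{eq:induct}
  P^{0,j}_{\beta\gamma}=\nu^\beta c_\gamma^j\qquad\text{for }|\beta|=l,\ |\gamma|=k-l.
\end{equation}
For $l=0$ there is nothing to prove. Assume \eqref{eq:induct} for some $l<k$. Fix $j$ and a word $\gamma$ of length $k-l-1$, and put
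\[
  f=X^\gamma u^j,\qquad b=(c^j_{i\gamma})_{i=1}^r\in\R^r.
\]
We must show that $b$ is a multiple of $\nu$, and we may assume $b\ne0$. By \eqref{eq:frozen},
\begin{equation}\label{eq:f}
  X^\beta X_if-\nu^\beta b_i\,\mu\in\mathcal M\qquad\text{for }|\beta|=l\text{ and all }i.
\end{equation}

Let $w\perp b$ and $W=\sum w_iX_i$. Then $X^\beta Wf\in\mathcal M$ for $|\beta|=l$ by \eqref{eq:f}, and for $|\beta|<l$ by \eqref{eq:frozen}. Also $X^\beta f\in\mathcal M$ for $|\beta|\le l$, by \eqref{eq:frozen}. Every word of length at most $N+l$ consists of a word of length at most $N$ followed by one of length at most $l$. Hence
\[
  \D_{N+l}Wf+\D_{N+l}f\subseteq\D_N\mathcal M.
\]
Choose $\beta$ of length $l$ and $i$ with $\nu^\beta b_i\ne0$. By Lemma \ref{lem:ore}, $W^NX^\beta X_if\in\D_N\mathcal M$. Applying $W^N$ to \eqref{eq:f} now shows that $w$ is good.

Thus $b^\perp\subseteq\nu^\perp$, so $b$ is a multiple of $\nu$. This proves \eqref{eq:induct} for $l+1$. For $l=k$, \eqref{eq:induct} is \eqref{eq:main}, and $|a|=1$ because $|P^0|=|\nu|=1$.
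\end{proof}

\section{Fields without the bracket condition}\label{sec:leaves}

The remaining cases follow by slicing. A smooth change of coordinates multiplies the measures $X^\alpha u$ by a common positive smooth factor, so it changes neither the polar nor the notion of singularity.

\begin{proof}[Proof of Theorem \ref{thm:main} in case \eqref{it:const}]
We may assume that $\dim\operatorname{Lie}(x)$ is a positive constant. The spaces $\operatorname{Lie}(x)$ then form a smooth involutive distribution. By the Frobenius theorem, we may work in a relatively compact box $I\times I'$ with coordinates $(y,z)$, in which the $X_i$ involve only $y$-derivatives and satisfy H\"ormander's condition on each slice $I\times\{z\}$.

Put $u_z=u(\cdot,z)$. Disintegrate $\omega=|D_X^ku|$ as $\int\omega_z\ud\pi(z)$, with probability measures $\omega_z$ on the slices. Testing against products $\varphi(y)\psi(z)$ shows that, for $\varphi\in C_c^\infty(I)$ and $|\alpha|=k$,
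\[
  \Big(\int\varphi P_\alpha\ud\omega_z\Big)\ud\pi(z)=\pair{X^\alpha u_z}{\varphi}\ud z.
\]
Let $\varphi$ run through a countable dense set. For $\pi^s$-almost every $z$ we obtain $P\omega_z=0$, which is impossible because $|P|=1$. Hence
\begin{equation}\label{eq:slices}
  \mathrm d\pi=g(z)\ud z,\qquad D_X^ku_z=g(z)P\omega_z\quad\text{for almost every }z.
\end{equation}
In the same way, the derivatives of $u_z$ of order less than $k$ are the slices of those of $u$. So $u_z\in BV^k_X(I;\R^m)$ for almost every $z$.

Let $E$ be the set where $P$ is not of the form \eqref{eq:main}. By case \eqref{it:H}, the restriction of $g(z)\omega_z$ to $E$ is absolutely continuous on almost every slice. By Fubini's theorem, the restriction of $\omega$ to $E$ is absolutely continuous. That is, $\omega^s(E)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in case \eqref{it:an}]
We may assume that $\Omega$ is connected. Let $A$ be the closed set where $\dim\operat\operatorname{Lie}(x)$ is less than its maximum. It lies in the zero set of a non-trivial analytic minor, so $|A|=0$. By Nagano's theorem \cite{Na}, $\dim\operatorname{Lie}(x)$ is constant along the integral curves of each $X_i$, so $A$ is invariant under their flows.

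Case \eqref{it:const} applies on $\Omega\setminus A$, and it remains to show that $|D^k_Xu|(A)=0$. Each entry of $D_X^ku$ has the form $X_if$ with $f\in L^1_\loc$. We may assume that $X_i$ is not identically zero.

Near a point where $X_i\ne0$, choose coordinates $(y,z)$ with $X_i=\partial_y$. There $A=I\times A'$ with $|A'|=0$. The first assertion of \eqref{eq:slices}, for the single field $X_i$ and the function $f$, shows that $|X_if|(I\times A')=0$.

The zero set $A_i$ of $X_i$ is also null. Take $\eta\in C_c^\infty(\R)$ with $\eta(0)=1$, and put $\eta_\eps=\eta(|X_i|^2/\eps^2)$, where $|X_i|$ is the Euclidean length. Since $X_i(|X_i|^2)=O(|X_i|^2)$ locally, the functions $X_i^*(\varphi\eta_\eps)$ are uniformly bounded for each test function $\varphi$. They tend to zero outside $A_i$. By dominated convergence,
\[
  \int_{A_i}\varphi\ud(X_if)=\lim_{\eps\to0}\int f\,X_i^*(\varphi\eta_\eps)=0.
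\]
Hence $|X_if|(A_i)=0$, and so $|X_if|(A)=0$.
\end{proof}

\subsection*{AI declaration}

This paper, including its proofs, was written by an AI system. It has not been refereed.

\end{document}
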